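\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,tcolorbox,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\tcbset{colback=white,colframe=black,coltitle=black,colbacktitle=gray!20,fonttitle=\bfseries}

\title{On approximating the number of knapsack solutions\\ in near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Counting the subsets of $n$ weighted items that fit in a knapsack is a basic \#P-hard problem. We give a randomized algorithm that approximates this number within a factor of $\e^{\pm\eps}$ in time $\tO(n+\eps^{-2})$. The fastest previous algorithm we know of takes time $\tO(n^{1.5}\eps^{-2})$. Our bound is optimal up to logarithmic factors for $n^{-1/2}\le\eps\le 1/3$. The algorithm treats the knapsack constraint as a threshold on a likelihood ratio, and starts from the family of extrapolated models that Feng and Fu used to approximate $f$-divergences. The same running time holds for the probability of any halfspace under a marginally bounded product distribution, and for the Bayes error between two such distributions.
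\end{abstract}

\section{Introduction}

Let $w_1,\dots,w_n$ and $W$ be positive integers. The set of \emph{knapsack solutions} is
\[
\Omega=\Big\{x\in\{0,1\}^n \;\Big|\; \sum_{i=1}^n w_ix_i\le W\Big\}.
\]
Computing $|\Omega|$ exactly is \#P-hard. The ratio $|\Omega|/2^n$ is a tail probability of a weighted sum of fair coins. It can be exponentially small, so uniform sampling does not give a relative approximation. The problem has been a test case for several central methods of approximate counting, including Markov chains~\cite{DFKKPV93,MS04}, dynamic programming with rounding~\cite{Dyer03}, and deterministic compression~\cite{GKMSVV11}.

\begin{problem}\label{prob:knapsack}
Approximating the number of knapsack solutions.
\begin{itemize}
\item \textbf{Input}: positive integers $w_1,\dots,w_n,W$ and an error bound $0<\eps<1$;
\item \textbf{Output}: a number $\hat Z$ with $\e^{-\eps}|\Omega|\le\hat Z\le\e^{\eps}|\Omega|$.
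\end{itemize}
\end{problem}

A randomized algorithm solves the problem if its output is correct with probability at least $2/3$. As in~\cite{FJ25}, we work on a word RAM in which an input integer fits in a word. Words have $\Omega(\log(nW/\eps))$ bits, and drawing a uniform integer from a given range takes one step. The output is a floating-point number. The notation $\tO$ hides factors polynomial in $\log(n/\eps)$.

\subsection{Algorithm for counting knapsack solutions}

Morris and Sinclair~\cite{MS04} gave the first polynomial-time approximation scheme for Problem~\ref{prob:knapsack}. The table lists the main later running times known to us.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Reference & Running time & Type\\ \hline
Dyer~\cite{Dyer03} & $\tO(n^{2.5}+n^2\eps^{-2})$ & randomized\\
Gopalan et al.~\cite{GKMSVV11} & $\tO(n^3\eps^{-1})$ & deterministic\\
Gawrychowski, Markin and Weimann~\cite{GMW18} & $\tO(n^{2.5}\eps^{-1.5})$ & deterministic\\
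Feng and Jin~\cite{FJ25} & $\tO(n^{1.5}\eps^{-2})$ & randomized\\
This paper & $\tO(n+\eps^{-2})$ & randomized\\ \hline
\end{tabular}
\end{center}

Feng and Jin were the first to go below quadratic time in $n$. Their result leaves two questions.

\begin{tcolorbox}[title=Questions]
\begin{itemize}
\item Can the number of knapsack solutions be approximated in near-linear time?
\item Can the Monte Carlo cost $\eps^{-2}$ be added to the cost of reading the input, instead of being multiplied by a power of $n$?
\end{itemize}
\end{tcolorbox}

Our main result answers both questions positively.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that solves Problem~\ref{prob:knapsack} in time $\tO(n+\eps^{-2})$.
\end{theorem}

If every weight is $W+1$ then $|\Omega|=1$, and lowering one weight to $W$ gives $|\Omega|=2$. Hence $\Omega(n)$ time is necessary for $\eps\le1/3$, and Theorem~\ref{thm:main} is optimal up to logarithmic factors for $n^{-1/2}\le\eps\le1/3$. In particular, error $n^{-1/2}$ costs essentially no more than constant error. The bound is the best one in the table for all $\eps\ge n^{-3}$. The hidden constants and logarithmic factors are large, and we have not optimized them.

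\subsection{Algorithms for other product distributions}

\begin{definition}[marginal lower bound]
Let $0<b\le1/2$. A product distribution $\mu$ on $\{0,1\}^n$ is \emph{$b$-marginally bounded} if each marginal $\mu_i=\Pr_{X\sim\mu}[X_i=1]$ lies in $[b,1-b]$.
\end{definition}

We assume that the marginals are rationals stored in $O(1)$ words each.

\begin{theorem}\label{thm:product}
Fix $b$. Given a $b$-marginally bounded product distribution $\mu$ and integers $w_1,\dots,w_n,W$ of either sign, one can approximate $\Pr_{X\sim\mu}[w\cdot X\le W]$ within a factor of $\e^{\pm\eps}$, with probability at least $2/3$, in time $\tO_b(n+\eps^{-2})$.
\end{theorem}

The quantity $1-d_{\mathrm{TV}}(\nu,\mu)=\sum_x\min\{\nu(x),\mu(x)\}$ is twice the Bayes error for testing $\nu$ against $\mu$ with equal priors.

\begin{corollary}\label{cor:bayes}
Fix $b$. For two $b$-marginally bounded product distributions, $1-d_{\mathrm{TV}}(\nu,\mu)$ can be approximated within a factor of $\e^{\pm\eps}$, with probability at least $2/3$, in time $\tO_b(n+\eps^{-2})$.
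\end{corollary}

\subsection{Related work and open problems}

\paragraph{Related work}
Our starting point is the algorithm of Feng and Fu~\cite{FF25} for the $\chi^\alpha$-divergence between two Ising models $\nu$ and $\mu$. They observe that $\nu^t/\mu^{t-1}$ is proportional to another Ising model, so the $t$-th moment of $\nu/\mu$ is a ratio of partition functions. To sum over a threshold set of $\nu/\mu$, they sample from these extrapolated models and test membership in the set. They also use that two models with close parameters have a well-controlled likelihood ratio. We use both ideas, with an exponent $t$ that depends on the instance and can be as large as $n$. Exponential changes of measure are also a classical tool in rare-event simulation~\cite{Sie76}.

Several other ingredients have precedents. Our sampler combines the generation of a biased bit from the binary digits of its bias~\cite{KY76} with the use of the Walsh--Hadamard transform to evaluate many parities at once, familiar from the Goldreich--Levin algorithm~\cite{GL89,Lev93}. Averaging over all recombinations of independent samples gives a $U$-statistic, also called a product-form estimator~\cite{KCJ22}. Lemma~\ref{lem:chi} is in the spirit of the entropic proof of Chang's inequality~\cite{IMR14} and of hypercontractivity for global functions~\cite{KLLM24}, but we prove it directly. Lemma~\ref{lem:lists} combines the compression of cumulative counts from~\cite{GKMSVV11,GMW18} with Dyer's scheme of rounding and then sampling. Concentration was used to obtain a square-root saving in~\cite{Dyer03,FJ25} as well.

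Relative approximation of $d_{\mathrm{TV}}$ has been studied for product distributions and spin systems~\cite{FGJW23,FLY25,LY26}. Such algorithms do not give a relative approximation of $1-d_{\mathrm{TV}}$. For that quantity, Bhattacharyya et al.~\cite{BGMMPV25} gave a deterministic polynomial-time scheme for product distributions, which needs no marginal lower bound.

\paragraph{Open problems}
We do not know whether a deterministic algorithm can run in near-linear time, even for constant $\eps$. It would also be interesting to improve the term $\eps^{-2}$ while keeping the term $n$, and to handle items with large multiplicities or several knapsack constraints.

\section{Algorithm overview}\label{sec:overview}

We delete the items heavier than $W$ and sort the rest, so that $w_1\le\dots\le w_n\le W$. We may assume $n\ge2$. Let $\ell$ be the least integer with $\ell\ge40$ and $2^\ell\ge\max\{n,10^7\ell^3\eps^{-2}\}$, and define
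\begin{equation}\label{eq:parameters}
N=2^\ell,\qquad k=550\,\ell^3,\qquad \kappa=10^5n.
\end{equation}
Then $\ell=O(\log(n/\eps))$ and $N=\tO(n+\eps^{-2})$. We will use that $\ln\kappa\le\ell$ and $\kappa\le N^2$.

Put $a_i=w_i/W$. For $t\ge0$, define the product distribution
\[
\pi^{(t)}(x)=\frac{\e^{-t\,a\cdot x}}{Z_t},\qquad\text{where } Z_t=\prod_{i=1}^n(1+\e^{-ta_i}).
\]
Let $\mu=\pi^{(0)}$, which is uniform, and let $\nu=\pi^{(1)}$. Both are Ising models on the empty graph, and $\pi^{(t)}\propto\nu^t/\mu^{t-1}$ is the family of~\cite{FF25}. Moreover,
\[
\Omega=\Big\{x \;\Big|\; \frac{\nu(x)}{\mu(x)}\ge\frac{Z_0}{\e Z_1}\Big\}
\qquad\text{and}\qquad
\E_\mu\Big[\Big(\frac{\nu}{\mu}\Big)^t\Big]=\frac{Z_0^{t-1}Z_t}{Z_1^t}.
\]
Markov's inequality for the $t$-th moment gives $|\Omega|\le\e^tZ_t$. For a suitable $t$, this loses only a linear factor.

\begin{lemma}\label{lem:moment}
In time $\tO(n)$ one can find an integer $0\le t\le n$ with $\e^tZ_t\le4\e^2n|\Omega|$.
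\end{lemma}

Let $\mu_\Omega$ be the uniform distribution on $\Omega$. For this $t$ and every $x$,
\begin{equation}\label{eq:tilt}
\frac{\mu_\Omega(x)}{\pi^{(t)}(x)}\le\frac{\e^tZ_t}{|\Omega|}\le4\e^2n.
\end{equation}
Importance sampling from $\pi^{(t)}$ therefore needs $O(n\eps^{-2})$ samples, each costing $O(n)$ time. The next two subsections each remove one factor of $n$.

\subsection{Reducing the cost of a sample}

We never need to see a sample $X$ in full. Its total weight and its log-probability are enough, and both are affine functions of $X$. In Section~\ref{sec:batch} we construct $N$ correlated samples for which all $N$ values of a linear function can be computed in time $\tO(N)$. In terms of variance, they are as good as independent samples up to a constant factor.

The construction needs marginals that are multiples of $1/N$. We therefore replace $\pi^{(t)}$ by a product distribution $Q$ with nearby parameters. We also arrange that the marginals of $Q$ do not drop too quickly along the sorted order.

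\begin{lemma}\label{lem:proposal}
In time $\tO(n)$ one can compute a product distribution $Q$, with marginals $q_1,\dots,q_n$, such that the following hold.
\begin{enumerate}
\item[(a)] Each $Nq_i$ is an integer in $[1,N/2]$.
\item[(b)] The likelihood ratio $g=\mu_\Omega/Q$ satisfies $g(x)\le\kappa$ for all $x$.
\item[(c)] For each $i$ there is a set $I_i\subseteq\{1,\dots,i\}$ with $|I_i|\ge1/(2\ell q_i)$ and $q_j\le4q_i$ for all $j\in I_i$.
\end{enumerate}
\end{lemma}

\subsection{Reducing the number of samples}

We split the items into $k$ random groups and draw $N$ samples for each group. Choosing one sample from every group gives $N^k$ points of the cube, and our estimator averages over all of them. The main term in its variance depends only on the marginal of $\mu_\Omega$ on a single group. The next lemma shows that this marginal is much closer to $Q$ than $\mu_\Omega$ itself is. We write $P_A$ for the marginal of a distribution $P$ on the coordinates in $A$, and $\chi^2(P\|Q)=\E_Q[(P/Q-1)^2]$.

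\begin{lemma}\label{lem:chi}
Let $A$ contain each item independently with probability $1/k$. Then
\[
\E_A\big[\chi^2\big((\mu_\Omega)_A\,\|\,Q_A\big)\big]\le2.
\]
\end{lemma}

Property (c) is what makes this possible. For illustration, let half of the items have $a_i=0.51$ and the rest have $a_i=1$. Each item lies in a $1/(n+1)$ fraction of the solutions, but $\pi^{(t)}$ selects a given heavy item with probability only about $n^{-1.96}$. With $\pi^{(t)}$ in place of $Q$, the left-hand side would be polynomially large.

It remains to evaluate the average over $N^k$ points. This is a weighted knapsack problem with only $k$ variables, and we solve it by compression followed by sampling.

\subsection{Organization of the paper}

Section~\ref{sec:ratio} proves the three lemmas above, and Section~\ref{sec:batch} gives the sampler. Section~\ref{sec:algorithm} presents the full algorithm and proves Theorem~\ref{thm:main}. Section~\ref{sec:other} proves Theorem~\ref{thm:product} and Corollary~\ref{cor:bayes}.

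\section{Bounds on the likelihood ratio}\label{sec:ratio}

\subsection{Choosing a member of the family}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
We first show that some real $t\ge0$ satisfies $\e^tZ_t\le4n|\Omega|$. If $\pi^{(0)}(\Omega)\ge1/2$, take $t=0$. Otherwise, since $\pi^{(t)}(\Omega)$ is continuous and tends to $1$ as $t\to\infty$, there is a $t$ with $\pi^{(t)}(\Omega)=1/2$.

Let $p_i=1/(1+\e^{ta_i})$ be the marginals of $\pi^{(t)}$, and let $x^i$ be $x$ with its $i$-th coordinate set to $1$. The Efron--Stein inequality bounds the variance of a function of independent variables by the sum of its expected variances in the individual coordinates. Since $\Omega$ is closed downwards, applying it to $\one_\Omega$ gives
\[
\frac14\le\sum_{i=1}^n\ \sum_{x\in\Omega:\,x^i\notin\Omega}(1-p_i)\,\pi^{(t)}(x^i)\le n|\Omega|\cdot\frac{\e^{-t}}{Z_t}.
\]
The last step uses $a\cdot x^i>1$.

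It now suffices to minimize the convex function $\psi(t)=t+\ln Z_t$ to within additive error $2$. Its derivative is
\[
\psi'(t)=1-\sum_{i=1}^n\frac{a_i}{1+\e^{ta_i}}\le1.
\]
Since $a\e^{-na}\le1/(\e n)$ for $a\ge0$, we have $\psi'(n)\ge1-1/\e$. So $\psi$ has a minimizer $t^*\in[0,n]$.

We can estimate $\psi'$ within $1/n$ in time $\tO(n)$. By binary search, we find an integer $t\in[0,n]$ such that the estimate at $t$ is nonnegative, and either $t=0$ or the estimate at $t-1$ is negative. There are three cases.
\begin{itemize}
\item If $t^*\ge t$, then $\psi'(t)\ge-1/n$ and convexity give $\psi(t)\le\psi(t^*)+1$.
\item If $t-1<t^*<t$, then $\psi'\le1$ gives the same bound.
\item If $t^*\le t-1$, then $\psi'(t-1)\le1/n$ gives $\psi(t-1)\le\psi(t^*)+1$, and hence $\psi(t)\le\psi(t^*)+2$.\qedhere
\end{itemize}
\end{proof}

\subsection{Perturbing the parameters}\label{sec:perturb}

\begin{proof}[Proof of Lemma~\ref{lem:proposal}]
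Take $t$ from Lemma~\ref{lem:moment}. The marginals of $\pi^{(t)}$ satisfy $1/2\ge p_1\ge\dots\ge p_n>0$. Compute multiples $\bar p_i$ of $1/N$ with $p_i\le\bar p_i\le\min\{1/2,\,p_i+2/N\}$. Replacing $\bar p_i$ by $\min_{j\le i}\bar p_j$ preserves these bounds, so we may assume that $\bar p_i$ is nonincreasing. Define
\[
z_0=2,\qquad z_i=\min\{1/\bar p_i,\ z_{i-1}+\ell\},\qquad q_i=\lceil N/z_i\rceil/N.
\]
These are rationals with $O(\ell)$ bits. The sequence $z_i$ is nondecreasing and lies in $[2,N]$. This proves (a), and also gives
\[
p_i\le\bar p_i\le1/z_i\le q_i\le\min\{2/z_i,\ 1/z_i+1/N\}.
\]

If $1/z_i>\bar p_i$, then $z_i=z_{i-1}+\ell$, and so $\ell/z_i=1-z_{i-1}/z_i\le\ln(z_i/z_{i-1})$. Summing over $i$ gives $\sum_i(1/z_i-\bar p_i)\le(\ln N)/\ell\le1$. Hence
\begin{equation}\label{eq:distance}
\sum_{i=1}^n(q_i-p_i)\le1+3n/N\le4.
\end{equation}
Since $p_i\le q_i\le1/2$, every $x$ satisfies
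\[
\frac{\pi^{(t)}(x)}{Q(x)}\le\prod_{i=1}^n\frac{1-p_i}{1-q_i}\le\exp\Big(2\sum_{i=1}^n(q_i-p_i)\Big)\le\e^8.
\]
Together with~\eqref{eq:tilt}, this gives $g\le4\e^{10}n\le\kappa$, which is (b).

For (c), let $m=\lceil1/(2\ell q_i)\rceil$. We have $m\le i$, because $1/q_i\le z_i\le2+\ell i\le2\ell i$. Take $I_i=\{i-m+1,\dots,i\}$. For $j\in I_i$,
\[
z_j\ge z_i-\ell(i-j)\ge\frac1{q_i}-\frac1{2q_i}=\frac{1}{2q_i},
\]
and therefore $q_j\le2/z_j\le4q_i$.
\end{proof}

\subsection{The \texorpdfstring{$\chi^2$}{chi-square}-divergence on a random group}\label{sec:chi}

Let $\phi_i(x)=(x_i-q_i)/\sqrt{q_i(1-q_i)}$ and $\phi_T=\prod_{i\in T}\phi_i$. The functions $\phi_T$, for $T\subseteq[n]$, form an orthonormal basis under $Q$. Write $g=\sum_T\hat g(T)\phi_T$. Then $\hat g(\emptyset)=1$ and $\sum_T\hat g(T)^2=\E_Q[g^2]\le\kappa$.

For $A\subseteq[n]$ and $\sigma\in\{0,1\}^A$, define
\[
g_A(\sigma)=\E_Q[g\mid x_A=\sigma]=\frac{(\mu_\Omega)_A(\sigma)}{Q_A(\sigma)},
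\qquad
\Gamma(A,\sigma)=\sum_{i\notin A}\E_Q[g\phi_i\mid x_A=\sigma]^2.
\]
Bessel's inequality, applied conditionally on $x_A=\sigma$, gives
\begin{equation}\label{eq:bessel}
\Gamma(A,\sigma)\le\E_Q[g^2\mid x_A=\sigma]\le\kappa\,g_A(\sigma).
\end{equation}
The next lemma usually gives a much better bound. Call $A$ \emph{good} if $|I_i\setminus A|\ge|I_i|/2$ for every $i$ with $|I_i|\ge3\ell$.

\begin{lemma}\label{lem:pinning}
If $A$ is good and $g_A(\sigma)\ge1/\kappa$, then $\Gamma(A,\sigma)\le512\,\ell^3g_A(\sigma)^2$.
\end{lemma}

\begin{proof}
Let $P$ be the distribution of the coordinates outside $A$ under $\mu_\Omega$, conditioned on $x_A=\sigma$. Let $r_i$, for $i\notin A$, be its marginals. Then
\begin{equation}\label{eq:gamma}
\Gamma(A,\sigma)=g_A(\sigma)^2\sum_{i\notin A}\frac{(r_i-q_i)^2}{q_i(1-q_i)}.
\end{equation}

The density of $P$ with respect to $Q_{[n]\setminus A}$ is at most $\kappa/g_A(\sigma)\le\kappa^2$. So the KL-divergence between them is at most $2\ln\kappa\le2\ell$. Let $d(r\|q)$ be the KL-divergence between two Bernoulli distributions. The KL-divergence from a product distribution is at least the sum of the divergences of the marginals, so
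\begin{equation}\label{eq:kl}
\sum_{i\notin A}d(r_i\|q_i)\le2\ell.
\end{equation}
The second derivative of $d(\cdot\|q)$ at $r$ is at least $1/r$. Hence, by Taylor's theorem,
\begin{equation}\label{eq:taylor}
d(r\|q)\ge\frac{(r-q)^2}{2\max\{r,q\}}.
\end{equation}

We claim that $r_i\le64\ell^2q_i$ for every $i\notin A$. If $|I_i|<3\ell$, then Lemma~\ref{lem:proposal}(c) gives $q_i>1/(6\ell^2)$, and the claim follows from $r_i\le1$. So assume that $|I_i|\ge3\ell$ and $r_i>8q_i$.

Consider $j\in I_i\setminus A$. Since $w_j\le w_i$, exchanging item $i$ for item $j$ maps the solutions containing $i$ but not $j$ injectively to solutions containing $j$ but not $i$. The exchange does not change $x_A$. Thus $r_j\ge r_i>8q_i\ge2q_j$, and~\eqref{eq:taylor} gives $d(r_j\|q_j)\ge r_j/8\ge r_i/8$. As $A$ is good, there are at least $|I_i|/2$ such indices $j$. By~\eqref{eq:kl}, we get $r_i\le32\ell/|I_i|\le64\ell^2q_i$, which proves the claim.

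Finally, the claim, \eqref{eq:taylor} and $q_i\le1/2$ imply
\[
\frac{(r_i-q_i)^2}{q_i(1-q_i)}\le4\max\Big\{1,\frac{r_i}{q_i}\Big\}\,d(r_i\|q_i)\le256\,\ell^2\,d(r_i\|q_i).
\]
The lemma follows from~\eqref{eq:gamma} and~\eqref{eq:kl}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chi}]
Let $A$ contain each item independently with probability $\rho\le1/16$, and draw $\sigma\sim Q_A$. By Parseval's identity,
\begin{equation}\label{eq:Phi}
\Phi(\rho):=\sum_T\rho^{|T|}\hat g(T)^2=\E[g_A(\sigma)^2]=1+\E_A\big[\chi^2\big((\mu_\Omega)_A\,\|\,Q_A\big)\big].
\end{equation}
For $i\notin A$ we have $\E_Q[g\phi_i\mid x_A]=\sum_{S\subseteq A}\hat g(S\cup\{i\})\phi_S$. Using Parseval's identity again,
\[
\E[\Gamma(A,\sigma)]=\sum_T\sum_{i\in T}(1-\rho)\rho^{|T|-1}\hat g(T)^2=(1-\rho)\Phi'(\rho).
\]

A fixed set of size $m\ge3\ell$ has more than half of its elements in $A$ with probability at most $2^m\rho^{m/2}\le2^{-m}\le N^{-3}$. Hence $A$ is good except with probability $N^{-2}\le1/\kappa$. We bound $\E[\Gamma(A,\sigma)]$ in three parts.
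\begin{itemize}
\item The sets $A$ that are not good contribute at most $1$, by~\eqref{eq:bessel} and $\E_\sigma[g_A(\sigma)]=1$.
\item The pairs with $g_A(\sigma)<1/\kappa$ contribute at most $1$, by~\eqref{eq:bessel}.
\item The remaining pairs contribute at most $512\ell^3\Phi(\rho)$, by Lemma~\ref{lem:pinning}.
\end{itemize}
Since $\Phi\ge1$, it follows that
\[
\Phi'(\rho)\le\tfrac{16}{15}\cdot514\,\ell^3\,\Phi(\rho)\le k\,\Phi(\rho)\qquad\text{for }0\le\rho\le1/16.
\]
As $\Phi(0)=1$, we conclude that $\Phi(1/k)\le\e<3$.
\end{proof}

\section{Algorithm for sampling in batches}\label{sec:batch}

Fix a set $A$ of items. We index a batch of $N$ samples by the group $G=\mathbb F_2^\ell$. Write the binary expansion $Nq_i=\sum_{c=0}^{\ell-1}\beta_{i,c}2^c$.

\begin{tcolorbox}[title=Algorithm for drawing a batch]
\begin{itemize}
\item Permute $G$ uniformly at random. Cut off consecutive blocks $Y_0,\dots,Y_{\ell-1}$ of sizes $|Y_c|=2^c$. For $i\in A$, let $B_i=\bigcup_{c:\,\beta_{i,c}=1}Y_c$.
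\item For each $i\in A$, draw an independent uniform shift $y_i\in G$.
\item For $j\in G$, define $X^{(j)}\in\{0,1\}^A$ by $X^{(j)}_i=\one[j+y_i\in B_i]$.
\end{itemize}
\end{tcolorbox}

The algorithm stores only the blocks and the shifts. For $T\subseteq A$, let $\bar\phi_T=\frac1N\sum_{j\in G}\phi_T(X^{(j)})$. Note that $\bar\phi_\emptyset=1$.

\begin{lemma}\label{lem:batch}
A batch has the following properties.
\begin{enumerate}
\item[(a)] Each $X^{(j)}$ has distribution $Q_A$.
\item[(b)] For any integer vector $h\in\mathbb Z^A$, the $N$ values $h\cdot X^{(j)}$ can be computed exactly with $O(N\ell^2)$ arithmetic operations on integers of magnitude at most $N^2\|h\|_1$.
\item[(c)] $\E[\bar\phi_T\bar\phi_{T'}]=0$ for $T\ne T'$, and $\E[\bar\phi_T^2]\le12/N$ for $T\ne\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the blocks. The rows $(X_i^{(j)})_{j\in G}$ are then independent for different $i$. Since $|B_i|=Nq_i$, each entry of row $i$ equals $1$ with probability $q_i$. This proves (a).

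For (b), let $H_c(y)$ be the sum of $h_i$ over the items with $y_i=y$ and $\beta_{i,c}=1$. The blocks are disjoint, so
\[
h\cdot X^{(j)}=\sum_{c=0}^{\ell-1}\sum_{y\in G}H_c(y)\,\one[j+y\in Y_c].
\]
This is a sum of $\ell$ convolutions over $G$. The fast Walsh--Hadamard transform computes each of them with $O(N\ell)$ operations on integers of the stated size.

For (c), again condition on the blocks. An item in exactly one of $T$ and $T'$ contributes an independent factor of mean zero to $\phi_T(X^{(j)})\phi_{T'}(X^{(j')})$. This gives the first statement.

For the second, write $m_i=Nq_i$. The correlation of $X_i^{(j)}$ and $X_i^{(j+\delta)}$ is
\[
\gamma_i(\delta)=\frac{|B_i\cap(B_i+\delta)|-m_i^2/N}{m_i(1-q_i)}\in[-1,1].
\]
The conditional expectation of $\bar\phi_T^2$ is therefore $\frac1N\sum_{\delta\in G}\prod_{i\in T}\gamma_i(\delta)$. For $|T|=1$ this is zero, because $\sum_\delta|B_i\cap(B_i+\delta)|=m_i^2$. If $T$ contains two distinct items $i$ and $i'$, it is at most $\frac1{2N}\sum_\delta(\gamma_i(\delta)^2+\gamma_{i'}(\delta)^2)$. So it suffices to show that $\E\sum_\delta\gamma_i(\delta)^2\le12$ for each $i$.

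Drop the index $i$, and let $\mathcal E$ be the number of quadruples in $B^4$ with sum zero. Then
\[
\sum_{\delta\in G}\gamma(\delta)^2=\frac{\mathcal E-m^4/N}{m^2(1-q)^2}.
\]
A zero-sum quadruple with a repeated entry consists of two equal pairs, so $B^4$ contains at most $3m^2$ of these. There are $N(N-1)(N-2)$ zero-sum quadruples in $G^4$ with distinct entries. Since $B$ is a uniform subset of size $m$, the expected number of them in $B^4$ is
\[
\frac{m(m-1)(m-2)(m-3)}{N-3}\le\frac{m^4}N.
\]
Hence $\E\sum_\delta\gamma(\delta)^2\le3/(1-q)^2\le12$.
\end{proof}

\section{Algorithm for counting knapsack solutions}\label{sec:algorithm}

Let $R=3\ell\sqrt{n\ell}$. We describe the algorithm with exact real arithmetic, and account for finite precision in Section~\ref{sec:together}.

\begin{tcolorbox}[title=Algorithm for Problem~\ref{prob:knapsack}]
\begin{itemize}
\item Compute $Q$ by Lemma~\ref{lem:proposal}.
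\item Place each item independently and uniformly into one of the groups $A_1,\dots,A_k$.
\item For each $v\in[k]$, draw an independent batch $(X^{(v,j)})_{j\in G}$ on $A_v$. Form a list of $N$ entries, where entry $j$ has \emph{size} and \emph{mass}
\[
s_{v,j}=\sum_{i\in A_v}w_iX_i^{(v,j)},\qquad u_{v,j}=\frac1{N\,Q_{A_v}(X^{(v,j)})}.
\]
\item If two masses in one list differ by a factor larger than $\e^R$, return $0$. Otherwise, use Lemma~\ref{lem:lists} to return an approximation of
\[
\tilde Z=\sum_{(j_1,\dots,j_k)\in G^k}\one\Big[\sum_{v=1}^ks_{v,j_v}\le W\Big]\prod_{v=1}^ku_{v,j_v}.
\]
\end{itemize}
\end{tcolorbox}

\subsection{The variance of the estimator}

\begin{lemma}\label{lem:variance}
$\E\big[(\tilde Z/|\Omega|-1)^2\big]\le25k/N$.
\end{lemma}

\begin{proof}
For $J=(j_1,\dots,j_k)$, let $X^J\in\{0,1\}^n$ agree with $X^{(v,j_v)}$ on each $A_v$. Since $g=\one_\Omega/(|\Omega|\,Q)$, we have
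\[
\frac{\tilde Z}{|\Omega|}=\frac1{N^k}\sum_Jg(X^J)=\sum_T\hat g(T)\prod_{v=1}^k\bar\phi_{v,\,T\cap A_v},
\]
where $\bar\phi_{v,S}$ denotes the average $\bar\phi_S$ for batch $v$. The term $T=\emptyset$ equals $1$.

Condition on the groups. The batches are independent, so by Lemma~\ref{lem:batch}(c) the terms for different sets $T$ are orthogonal. The product over $v$ has second moment at most $12/N$ if $T\neq\emptyset$ lies inside one group, and at most $(12/N)^2$ if $T$ meets two or more groups. A nonempty set $T$ lies inside one group with probability $k^{1-|T|}$. By~\eqref{eq:Phi} and Lemma~\ref{lem:chi},
\[
\E\Big[\Big(\frac{\tilde Z}{|\Omega|}-1\Big)^2\Big]
\le\frac{12k}N\sum_{T\ne\emptyset}k^{-|T|}\hat g(T)^2+\frac{144}{N^2}\sum_T\hat g(T)^2
\le\frac{24k}N+\frac{144\kappa}{N^2}.
\]
Finally, $144\kappa/N\le144\cdot10^5\le k$, because $\ell\ge40$.
\end{proof}

\subsection{Evaluating the estimator}

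\begin{lemma}\label{lem:lists}
Suppose that the masses within each list differ by a factor of at most $\e^R$. With probability at least $0.9$, one can approximate $\tilde Z$ within a factor of $\e^{\pm\eps/2}$ using $\tO\big(kN+k^4(R+\ell)^2+k\eps^{-2}\big)$ operations on sizes and masses.
\end{lemma}

\begin{proof}
For a list $L$, let $M_L(s)$ be the total mass of its entries of size at most $s$. We use two operations on lists.

\emph{Compression.} Sort $L$ by size, and let $c_1<c_2<\cdots$ be the prefix sums of the masses. Divide $L$ greedily into consecutive buckets: a bucket that starts at position $a$ contains all positions $a'\ge a$ with $c_{a'}\le(1+\frac1{2k})c_a$. Replace each bucket by one entry, whose mass is the mass of the bucket and whose size is the least size in the bucket.

Let $L'$ be the result. If the last bucket of size at most $s$ starts at $a$, then $M_{L'}(s)\le(1+\frac1{2k})c_a$ and $c_a\le M_L(s)$. Therefore
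\begin{equation}\label{eq:compress}
M_{L'}(s)\le\Big(1+\frac1{2k}\Big)M_L(s)\qquad\text{for all }s.
\end{equation}
The prefix sums at the starts of consecutive buckets grow by a factor larger than $1+\frac1{2k}$. So $L'$ has $O(1+k\ln(c_{|L|}/c_1))$ entries.

\emph{Product.} The list $L\times K$ has one entry for each pair of entries of $L$ and $K$, in which sizes add and masses multiply. We have $M_{L\times K}(s)=\sum_{(s',u')\in K}u'M_L(s-s')$, and symmetrically in $L$ and $K$. Thus a pointwise multiplicative bound on $M_L$ or on $M_K$ passes to the product.

Compress the $k$ input lists to obtain $L_1,\dots,L_k$. Set $P_1=L_1$, and let $P_v$ be the compression of $P_{v-1}\times L_v$ for $v=2,\dots,k$. Each entry of $P_v$ represents a set of tuples $(j_1,\dots,j_v)$, and these sets partition $G^v$. The mass of an entry is the total mass of its tuples. Its size is at most the true size of each of its tuples.

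The total mass of all tuples in $G^v$ is at most $(N\e^R)^v$ times the mass of any one of them. Hence $L_v$ has $O(k(R+\ell))$ entries and $P_v$ has $O(k^2(R+\ell))$ entries. All lists can therefore be built with $\tO(kN+k^4(R+\ell)^2)$ operations.

Let $U=M_{P_k}(W)$. Every tuple of true size at most $W$ is counted in $U$. There are fewer than $2k$ compressions, so~\eqref{eq:compress} gives
\[
\tilde Z\le U\le\e\tilde Z.
\]
If $U=0$, return $0$. Otherwise we sample from the tuples counted in $U$, in proportion to their masses. To do so, choose an entry of $P_k$ of size at most $W$ in proportion to its mass. Then undo the compressions one at a time, each time choosing a member of the current bucket in proportion to its mass. With prefix sums stored for every bucket, one sample takes $O(k)$ binary searches.

The sampled tuple has true size at most $W$ with probability $\tilde Z/U\ge1/3$. Draw $\lceil1000\eps^{-2}\rceil$ samples, and return $U$ times the fraction that have this property. By Chebyshev's inequality, the relative error exceeds $\eps/4$ with probability at most $48/1000$.
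\end{proof}

\subsection{Putting everything together (Proof of Theorem~\ref{thm:main})}\label{sec:together}

\paragraph{Running time}
Let $\theta_i=\ln\frac{1-q_i}{q_i}$, so that $|\theta_i|\le\ell$. Then
\begin{equation}\label{eq:logmass}
\ln u_{v,j}=-\ln N-\sum_{i\in A_v}\ln(1-q_i)+\sum_{i\in A_v}\theta_iX_i^{(v,j)}.
\end{equation}
The sizes and masses of a list thus come from two applications of Lemma~\ref{lem:batch}(b). All lists are built in time $\tO(kN)$. Since $R^2=9n\ell^3$ and $k=O(\ell^3)$, Lemma~\ref{lem:lists} takes time $\tO(N)$. The total time is $\tO(n+\eps^{-2})$.

\paragraph{Correctness}
By Lemma~\ref{lem:batch}(a) and Hoeffding's inequality, the last sum in~\eqref{eq:logmass} deviates from its mean by more than $\ell\sqrt{n\ell}$ with probability at most $2\e^{-2\ell}\le2N^{-2}$. By a union bound over the $kN$ samples, the test on the masses fails with probability at most $2k/N\le0.01$.

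By Lemma~\ref{lem:variance}, Markov's inequality and~\eqref{eq:parameters},
\[
\Pr\Big[\Big|\frac{\tilde Z}{|\Omega|}-1\Big|>\frac\eps8\Big]\le\frac{1600k}{N\eps^2}\le0.1.
\]
Combining this with Lemma~\ref{lem:lists}, the output is within a factor of $\e^{\pm3\eps/4}$ of $|\Omega|$ with probability at least $0.79$.

\paragraph{Precision}
The marginals $q_i$, the batches and all sizes are computed exactly. In~\eqref{eq:logmass} we round the logarithms, including each $\theta_i$, to multiples of $N^{-3}$. After scaling, Lemma~\ref{lem:batch}(b) is then applied to integers with $O(\ell)$ bits. The rounding changes the mass of each tuple, and hence $\tilde Z$, by a factor of $\e^{\pm O(1/N)}$. The definition of $R$ leaves room for this error in the test on the masses.

We store masses as floating-point numbers with $O(\ell)$ bits. Every mass and prefix sum in Lemma~\ref{lem:lists} is obtained in $O(k)$ stages. Each stage is a multiplication by an entry of a new list, or a sum of $\mathrm{poly}(N)$ positive terms. So all of them can be computed with relative error $N^{-C}$, for any desired constant $C$.

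For large $C$, buckets formed from these values obey the same bounds on their number, and $U\le3\tilde Z$ still holds. Each sampled tuple is within total variation distance $1/N$ of its ideal distribution, which changes the probability $\tilde Z/U\ge1/3$ by a factor of $\e^{\pm O(1/N)}$. Since $N\ge10^7\ell^3\eps^{-2}$, all these errors fit within the remaining factor $\e^{\pm\eps/4}$. This proves Theorem~\ref{thm:main}.\qed

\section{Algorithms for other product distributions}\label{sec:other}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Complement the coordinates with negative weight, adjusting $W$, and discard those with weight zero. If now $W<0$, the answer is $0$. A coordinate with $w_i>W$ must be $0$, so we remove it and record the factor $1-\mu_i$. We are back in the setting $0<w_1\le\dots\le w_n\le W$, and may again assume $n\ge2$.

Let $\lambda_i=\mu_i/(1-\mu_i)\in[b,1/b]$ and $\lambda^x=\prod_i\lambda_i^{x_i}$. It suffices to approximate $Z_\Omega=\sum_{x\in\Omega}\lambda^x$, which takes the place of $|\Omega|$. The distribution $\mu_\Omega$ is now $\mu$ conditioned on $\Omega$. We enlarge the constants in the definitions of $\ell,N,k,\kappa$ as functions of $b$, and make four changes to the proof.

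\emph{The family.} Use $\pi^{(t)}(x)=\lambda^x\e^{-t\,a\cdot x}/Z_t$, where $Z_t=\prod_i(1+\lambda_i\e^{-ta_i})$. Denote its marginals by $p_i'$. In the Efron--Stein bound we have $\pi^{(t)}(x^i)\le b^{-1}\lambda^x\e^{-t}/Z_t$, and so $\min_t\e^tZ_t\le4nZ_\Omega/b$. Since $p_i'\le\e^{-ta_i}/b$, we have $\psi'(n')\ge1-1/\e$ for $n'=\lceil n/b\rceil$. Binary search on $[0,n']$ with accuracy $1/n'$ finds a $t$ with $\mu_\Omega/\pi^{(t)}=O_b(n)$.

\emph{The perturbation.} For this $t$, let $p_i=1/(1+\e^{ta_i})$. Then $bp_i\le p_i'\le p_i/b$ and $p_i'\le1-b$. Construct $q_i$ and $I_i$ from the $p_i$ as in Section~\ref{sec:perturb}. Choose a multiple $q_i'$ of $1/N$ with
\[
0\le q_i'-p_i'-b(q_i-p_i)\le2/N,
\]
and let $Q$ have marginals $q_i'$. For $N\ge8/b$, this choice and~\eqref{eq:distance} give
\[
bq_i\le q_i'\le\frac{2q_i}b,\qquad p_i'\le q_i'\le1-\frac b4,\qquad\sum_{i=1}^n(q_i'-p_i')\le4.
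\]
Hence $\pi^{(t)}/Q\le\e^{16/b}$ and $g=O_b(n)$. Also $|I_i|\ge b/(2\ell q_i')$, and $q_j'\le8q_i'/b^2$ for $j\in I_i$.

\emph{The $\chi^2$-divergence.} In Lemma~\ref{lem:pinning}, exchanging item $i$ for item $j$ multiplies $\lambda^x$ by at least $b^2$. So $r_j\ge b^2r_i$ for $j\in I_i\setminus A$. If $r_i>16q_i'/b^4$, then $r_j>2q_j'$ and $d(r_j\|q_j')\ge b^2r_i/8$. The same two cases as before give $r_i=O_b(\ell^2)\,q_i'$ for every $i\notin A$. Since $1-q_i'\ge b/4$, Lemma~\ref{lem:pinning} holds with $O_b(\ell^3)$ in place of $512\ell^3$. Lemma~\ref{lem:chi} follows with $k=O_b(\ell^3)$.

\emph{The batches.} The constant $12$ in Lemma~\ref{lem:batch}(c) becomes $48/b^2$. The mass of a sample $X$ on $A_v$ is multiplied by $\prod_{i\in A_v}\lambda_i^{X_i}$. This adds $\ln\lambda_i$ to $\theta_i$, and $|\theta_i|\le\ell$ still holds for $\ell$ large enough.

With these changes, Lemma~\ref{lem:variance} gives relative variance $O_b(k/N)$, and the rest of Section~\ref{sec:algorithm} applies unchanged.
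\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bayes}]
The function $L(x)=\ln(\nu(x)/\mu(x))$ is affine. Round its $n+1$ coefficients to multiples of $1/\lceil(2n+2)/\eps\rceil$. This gives an affine function $\tilde L$ with $|\tilde L-L|\le\eps/2$ on the cube. Let $H=\{x\mid\tilde L(x)\ge0\}$. On $H$ we have $\mu\le\e^{\eps/2}\nu$, and outside $H$ we have $\nu\le\e^{\eps/2}\mu$. Therefore
\[
\sum_x\min\{\nu(x),\mu(x)\}\le\mu(H)+\nu(H^c)\le\e^{\eps/2}\sum_x\min\{\nu(x),\mu(x)\}.
\]
Both $H$ and $H^c$ are halfspaces with integer coefficients of $O_b(\log(n/\eps))$ bits. We approximate $\mu(H)$ and $\nu(H^c)$ by Theorem~\ref{thm:product} with error $\eps/2$, taking the median of a constant number of runs for each.
\end{proof}

\end{document}
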